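\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
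\newcommand{\ls}{\lesssim}

\begin{document}

\title[The Vlasov-Poisson-Balescu-Lenard system]{Stability of the Maxwellian for the Vlasov-Poisson-Balescu-Lenard system with Coulomb interaction in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness near a Maxwellian for the two-species Vlasov-Poisson system in $\R^3$ with the Balescu-Lenard collision operator. The interaction is Coulomb with no long-range cutoff, so the kernel is exponentially large and has the tail of the unknown in its denominator. The solution stays pointwise comparable to the Maxwellian, and the dielectric function never vanishes. The sum of the two species converges at the rates of the heat equation. Their difference and the electric field are $O(\exp(-\lambda(t\log t)^{2/3}))$.
\end{abstract}

\maketitle

\section{Introduction}

If the screening of collisions by the plasma itself is taken into account, two species with equal masses and opposite charges obey the Vlasov-Poisson-Balescu-Lenard system
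\begin{equation}\label{VPBL}
\begin{split}
&\pa_tF_\pm+v\cdot\na_xF_\pm\mp\na_x\phi\cdot\na_vF_\pm=Q(G,F_\pm),\qquad G=\tfrac12(F_++F_-),\\
&-\Delta_x\phi=\tfrac12\int_{\R^3}(F_+-F_-)\,dv,\qquad F_\pm|_{t=0}=F_{0,\pm},
\end{split}
\end{equation}
for $t\ge0$ and $x,v\in\R^3$. The collision operator of Balescu \cite{B} and Lenard \cite{Le} acts at each $(t,x)$ by
\begin{equation}\label{Q}
Q(G,F)=\na_v\cdot\int_{\R^3}\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot(v-v'))}{|\varepsilon(k,k\cdot v)|^2}\big(G(v')\na F(v)-F(v)\na G(v')\big)\,dk\,dv',
\end{equation}
with the dielectric function
\[
\varepsilon(k,k\cdot v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot\na G(v')}{k\cdot(v-v')+i0}\,dv'.
\]
The restriction $|k|\le k_0$ removes close encounters and is part of the definition of the Coulomb operator; $k_0>0$ is arbitrary. If one replaces $\varepsilon$ by $1$ and discards small $k$ by hand, then \eqref{VPBL} becomes the Vlasov-Poisson-Landau system. A positive factor in front of $Q$ would change nothing below.

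Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $m(u)=(2\pi)^{-1/2}e^{-u^2/2}$. For $(\omega,u)\in\Pi=S^2\times\R$ put
\[
\Ra f(\omega,u)=\int_{\omega\cdot v=u}f,\qquad \bar f=\frac{\Ra(\mu f)}{m},\qquad \Ra^*a(v)=\int_{S^2}a(\omega,\omega\cdot v)\,d\omega .
\]
We use two kinds of perturbation,
\[
F_\pm=\mu(1+g_\pm)=\mu e^{\mp\phi}(1+h_\pm),\qquad g_\pm=g_1\pm g_2,\quad h_\pm=h_1\pm h_2 .
\]
Then $\varepsilon=1+|k|^{-2}\Psi$ with $\omega=k/|k|$, $u=\omega\cdot v$, and the integral over $|k|$ in \eqref{Q} equals $J(\Psi)$, where
\[
\Psi(\omega,u)=\int_\R\frac{\pa_u\Ra G(\omega,u')}{u-u'+i0}\,du',\qquad J(\Psi)=\frac12\int_0^{k_0^2}\frac{y\,dy}{|y+\Psi|^2}.
\]
Hence $Q(G,\mu f)=\mu\,\cC f$, where
\begin{equation}\label{C}
\begin{gathered}
\cC f=(\na_v-v)\cdot(A\na_vf-fB),\qquad A=\Ra^*(\omega\otimes\omega\,\alpha),\quad B=\Ra^*(\omega\beta),\\
\alpha=mJ(\Psi)(1+\bar g_1),\qquad \beta=mJ(\Psi)\,\pa_u\bar g_1 .
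\end{gathered}
\end{equation}
With $\T=\pa_t+v\cdot\na_x$, the system takes the two equivalent forms
\begin{align}
&\T g_1=\cC(1+g_1)+(\na_v-v)\cdot(g_2\na\phi),\quad \T g_2+v\cdot\na\phi=\cC g_2+(\na_v-v)\cdot(g_1\na\phi),\label{geq}\\
&(\T\mp\na\phi\cdot\na_v)h_\pm=\pm\pa_t\phi\,(1+h_\pm)+\cC(1+h_\pm),\label{heq}
\end{align}
together with $-\Delta\phi=\int\mu g_2\,dv$.

\medskip\noindent{\bf Notation.} We write $\jb v=(1+|v|^2)^{1/2}$, $v=r\sigma$ with $\sigma\in S^2$, and
\[
\tau=1+t,\qquad \ell=1+\log\jb r,\qquad \nu=\tau^{-1}+\jb r^{-3},\qquad \theta=(\jb r/r)^{1/2}.
\]
On $\Pi$, a function of $r$ is evaluated at $r=|u|$. The inner product and norm of $L^2(\mu\,dv)$ are $\langle\cdot,\cdot\rangle$ and $|\cdot|_\mu$. The norm of $L^2(\mu\,dx\,dv)$ is $\|\cdot\|_\mu$. A hat denotes the Fourier transform in $x$. The constants $C$ (large), $\lambda$ (small) and those in $\ls$ may depend on $k_0$ and $N$, but not on time.

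\medskip
The data are described by $h_{0,\pm}$. For $F_{0,\pm}=\mu e^{\mp\phi_0}(1+h_{0,\pm})$, Poisson's equation reads
\begin{equation}\label{phi0}
(1-\Delta)\phi_0=\tfrac12\int\mu\,(e^{-\phi_0}h_{0,+}-e^{\phi_0}h_{0,-})\,dv+\phi_0-\sinh\phi_0 .
\end{equation}
Under \eqref{data} below, the contraction principle gives a unique small solution, and $|\pa^a\phi_0|\ls\epsilon\jb x^{-N-4}$ for $|a|\le N+1$.

\begin{theorem}\label{main}
Let $k_0>0$ and $N\ge16$. There is $\epsilon_0>0$ such that the following holds. Assume
\begin{equation}\label{data}
\epsilon:=\sum_\pm\sum_{|a|+|b|\le N}\sup_{x,v}\jb x^{N+4}\jb v^{N+1}|\pa_x^a\pa_v^bh_{0,\pm}|\le\epsilon_0,
\end{equation}
and let $F_{0,\pm}=\mu e^{\mp\phi_0}(1+h_{0,\pm})$ with $\phi_0$ given by \eqref{phi0}. Then \eqref{VPBL} has a global classical solution, unique in the class of Proposition \ref{local}.

(1) The dielectric function never vanishes, and for all $(t,x,v)$,
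\begin{equation}\label{pointwise}
(1-C\epsilon)\mu\le F_\pm\le(1+C\epsilon)\mu .
\end{equation}

(2) For $j=0,1,2$,
\begin{equation}\label{sumdecay}
\big\|\mu^{-1/2}\na_x^j(F_++F_--2\mu)(t)\big\|_{L^2_{x,v}}\le C\epsilon(1+t)^{-\frac34-\frac j2}.
\end{equation}

(3) The difference of the species and the field satisfy
\begin{equation}\label{diffdecay}
\big\|\mu^{-1/2}(F_+-F_-)(t)\big\|_{L^2_{x,v}}+\|\na\phi(t)\|_{L^2_x}\le C\epsilon\exp\big(-\lambda(t\log(e+t))^{2/3}\big).
\end{equation}
\end{theorem}

For the Vlasov-Poisson-Landau system, global solutions near a Maxwellian were found by Guo \cite{G12} in a periodic box, and by Strain and Zhu \cite{SZ} and Wang \cite{W} in $\R^3$. Wang noticed that the difference of the two species decouples from their sum at the linear level and, together with the field, decays like $\exp(-\lambda t^{2/3})$. Theorem \ref{main} treats the system of which that one is an approximation.

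Much less is known about \eqref{Q}. The linearized operator was studied by Merchant and Liboff \cite{ML} and by Strain \cite{S}, who proved that the kernel grows exponentially in the velocity. Nonlinear solutions were constructed by Duerinckx and Winter \cite{DW} in the spatially homogeneous case, and by Jung and Nguyen \cite{JN} in a periodic box. Both papers assume a regular interaction potential. Then $|\varepsilon|$ is bounded below near the Maxwellian, and the kernel is comparable to Landau's. For the Coulomb potential, \cite{DW} lists even local well-posedness of the homogeneous equation near a Maxwellian as an open problem.

The obstacle comes from weakly damped plasma waves. For large $|u|$ one has
\[
J(\Psi)\approx\frac{1}{2u^2\,|\pa_u\Ra G|},\qquad \pa_u\Ra G=-um\,\big(1+\bar g_1-u^{-1}\pa_u\bar g_1\big).
\]
So $\bar g_1$ and $\jb u^{-1}\pa_u\bar g_1$ must stay small \emph{uniformly in $(t,x,\omega,u)$}. The norms of \cite{G12,SZ,W} contain a Gaussian and give no such information. Moreover, transport makes velocity derivatives grow in time, and the usual remedy, a loss of weight for each derivative, is not affordable here.

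The proof has three main points.

First, in the variables $g_\pm,h_\pm$ the drag carries information towards large $|v|$. It therefore dissipates norms which have polynomial weights and no Gaussian. The waves increase this dissipation by the factor $\ell$, while the nonlocal part of the operator gains no such factor. Outside a fixed ball the nonlocal part can thus be absorbed.

Second, the Radon transform gains a derivative, so that $\jb u^{-1}\pa_u\bar g_1$ is as regular as $g_1$. Simultaneous rotations of $x$ and $v$, and a single field $\na_v+t\na_x$, then turn $L^2$ bounds into the required pointwise bound with no loss of weight.

Third, the source $\pa_t\phi$ in \eqref{heq} does not decay in $v$, and the response to it is too large for these norms. But at the linear level it appears only in $h_2$, which the dielectric function does not see. We subtract the freely streaming response and control its effect on $h_1$ by a trace inequality.

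Several tools come from earlier work. The factor $e^{\mp\phi}$ goes back to \cite{G12}. The passage to sum and difference, and the damping of the difference by the field, are from \cite{W}. The exponential growth of $J$ at the Maxwellian is from \cite{S}, and Radon transforms were used for this operator in \cite{DW}. For commuting vector fields in kinetic theory see \cite{Sm,CLN}. We also use velocity averaging \cite{GLPS}, Kawashima's compensating function \cite{K}, Fourier splitting \cite{Sch}, and the time-velocity splitting of Strain and Guo \cite{SG}.

\begin{remark}
Some relative smallness in the tail is needed. Add to $\mu$ a bump of height $\mu(v_0)^{3/4}$ at a large velocity $v_0$. This is small in the norms of \cite{G12,W}. But $\Im\Psi$ changes sign at a point where $-k_0^2<\Re\Psi<0$, so $\varepsilon$ has a real zero and $J$ is infinite there.
\end{remark}

\begin{remark}
No moment or orthogonality condition is imposed on $h_{0,\pm}$. If $F_{0,\pm}=\mu(1+h_{0,\pm})$ satisfies \eqref{data} and has zero charge density, then $\phi_0=0$ and the theorem applies. We do not treat unequal masses, or data whose tail has a temperature different from that of $\mu$. The logarithm in \eqref{diffdecay} is due to the drag exerted by the waves.
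\end{remark}

Section \ref{pre} contains the function spaces and the analysis of $J$. In Section \ref{energy} we construct local solutions and prove the energy estimates without Gaussian weight. In Section \ref{global} we prove the time decay and close the estimates.

\section{Preliminary}\label{pre}

Let $\Omega=x\times\na_x+v\times\na_v$. We use the vector fields
\[
\Gamma\in\{\pa_{x_i},\Omega_i\},\qquad Z\in\{\pa_{x_i},\Omega_i,\pa_{v_i}\},\qquad Y=\na_v+t\na_x .
\]
Both $\Gamma$ and $Y$ commute with $\T$. On functions of $(x,\omega,u)$ the fields act with $\na_v$ replaced by $\omega\pa_u$ and $v\times\na_v$ by $\omega\times\na_\omega$. With this convention they commute with $\Ra^*$. The symbol $Z^{\le n}$ denotes all products of at most $n$ fields, with the $\Omega_i$ acting first; other orderings are linear combinations of these. Norms of such expressions are summed, and similarly for $\Gamma^{\le n}$. Define
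\[
\cP_j=\{\na_x^jZ^{\le N-j}\}\quad(j=0,1,2),\qquad \cP_\circ=\{\na_xZ^{\le N-2}\},\qquad \cP_Y=\cP_\circ\cup Y\cP_\circ .
\]
Let $n(P)$ be the number of factors $\pa_{v_i}$ in $P$, not counting $Y$. For each of the five families and a weight $w(t,r)$ set
\[
|f|_*^2(t,r)=\sum_{P\in\cP_*}\nu^{2n(P)}\iint|Pf(t,x,r\sigma)|^2\,dx\,d\sigma,\qquad \|f\|_{*,w}=\big\|w|f|_*\big\|_{L^2_r},
\]
where $L^2_r=L^2(r^2\jb r^{-2}dr)$. On $\Pi$ we define $|a|_*(t,u)$ in the same way, with $\omega$ in place of $\sigma$, and $\|a\|_{*,w}=\|w|a|_*\|_{L^2(du)}$. All our weights satisfy $|\pa_r\log w|\ls\jb r^{-1}$. Note that $|f|_\circ\le|f|_1$ and $|f|_*\ls\tau|f|_0$. Multiplication by a function of $v$, or of $(\omega,u)$, whose $Z$-derivatives are all bounded is bounded for $|\cdot|_*$.

Fix $s=\frac25$ and $\eta=\frac1{200}$. For $*\in\{0,1,2,Y\}$ let
\[
W_*=\tau^{q_*}\jb r^s\nu^{\kappa_*},\qquad q_j=\tfrac14+\tfrac j2-\eta,\quad q_Y=q_0,\qquad \kappa_0=\kappa_Y=\tfrac12,\quad\kappa_1=\tfrac34,\quad\kappa_2=\tfrac54 .
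\]
Put $V=\max(1,\jb r\tau^{-1/3})^s$ and $\tW_*=W_*/V$. We have $W_1\ge\tau^{a-\eta}\jb r^{s-3a}$ for $0\le a\le\frac34$, and $W_Y\ge\tau^{-1/4-\eta}\jb r^s$. Taking $a=0.26$ and $a=0.555$, and comparing $\jb r^3$ with $\tau$, we find
\begin{equation}\label{weights}
\begin{gathered}
W_1W_Y\ge1,\qquad W_1\ge\tau^{11/20}\jb r^{-3/2},\qquad W_1\gtrsim V,\\
\tau^{-1}\ls\tW_*(r)\ls\tW_*(r')\ls\tau^{q_*}\quad\text{for }r'\le r .
\end{gathered}
\end{equation}
Finally let $K=50(N+10)$, $M=3K$ and $\chi=\chi_0(\jb r\tau^{-K})$. Here $\chi_0$ is smooth, $0\le y\chi_0'(y)\le\chi_0(y)/50$, $\chi_0(y)\sim\min(1,y)^{1/50}$, and $\chi_0(y)=1$ for $y\ge2$.

\begin{lemma}\label{product}
On $\R^3_x\times\R^3_v$ and on $\R^3_x\times\Pi$ we have
\begin{equation}\label{prod}
|fg|_*\ls|f|_*|g|_\circ+|f|_\circ|g|_*,\qquad \sup_{x,\sigma}|f|\ls|f|_\circ .
\end{equation}
For $\chi'\in\{1,\chi\}$,
\begin{equation}\label{emb}
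\sup_{r\ge1}\,(\chi'|f|_\circ)^2\ls\|f\|_{1,\chi'W_1}\|f\|_{Y,\chi'W_Y},
\end{equation}
and on $\Pi$ the supremum may be taken over all $u$. Also
\begin{equation}\label{hardy}
\big\|w\theta|f|_\circ\big\|_{L^2_r}\ls\|f\|_{1,w}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Sobolev's inequality on $SO(3)$ to the map $O\mapsto f(O\,\cdot,rO\sigma)\in L^2_x$. This bounds $\sup_\sigma\|f\|_{L^2_x}$ by $\|\Omega^{\le2}f\|_{L^2_{x,\sigma}}$. Let $P=\na_x^jZ^i$. In each Leibniz term of $P(fg)$, one factor carries at most $i/2$ of the fields $Z$, and we take its supremum in $\sigma$. If it carries none of the $j$ derivatives $\na_x$, we use $L^\infty_x\times L^2_x$ and $\|f\|_{L^\infty}\ls\|\na f\|_{H^1}$. Otherwise we use $L^3_x\times L^6_x$ and $\|g\|_{L^6}\ls\|\na g\|_{L^2}$. This proves \eqref{prod} for $*\ne Y$. The case $*=Y$ follows from the case $*=\circ$.

Since $\int f\,\na_xf\,dx=0$, we have $\pa_r\iint|Pf|^2=2\iint Pf\;\sigma\cdot YPf$. So the left side of \eqref{emb} is $\ls\int\chi'^2|f|_\circ|f|_Y\,dr$, and we use $W_1W_Y\ge1$. Finally \eqref{hardy} is Hardy's inequality near $v=0$, where $|\na_vf|_\circ\ls|f|_1$.
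\end{proof}

We next consider the Radon transform. We recall Plancherel's formula \cite{H},
\begin{equation}\label{plancherel}
\|\pa_u\Ra f\|_{L^2(\Pi)}^2=8\pi^2\|f\|^2_{L^2(\R^3)},\qquad\text{and its dual}\qquad\|\Ra^*\pa_ua\|_{L^2(\R^3)}\ls\|a\|_{L^2(\Pi)} .
\end{equation}

\begin{lemma}\label{radon}
We have
\begin{gather}
\|\bar f\|_{*,w}+\|\jb u^{-1}\pa_u\bar f\|_{*,w}\ls\|f\|_{*,w},\qquad\|\pa_u\bar f\|_{*,w}\ls\|\na_vf\|_{*,w},\label{avg}\\
|\Ra^*a|_*(r)\ls\frac1r\int_{-r}^r|a|_*\,du .\label{back}
\end{gather}
If $w=\tau^q\jb r^{s'}\nu^\kappa$ with $s'<\frac12$ and $\kappa\ge0$, then
\begin{equation}\label{back2}
\|\Ra^*a\|_{*,w}\ls\|a\|_{*,w},\qquad\|\Ra^*\pa_ua\|_{*,w}\ls\|a\|_{*,w/\jb u}.
\end{equation}
\end{lemma}
\begin{proof}
Write $v=u\omega+y$ with $y\perp\omega$. Then $\bar f$ is the standard Gaussian average of $f$ in $y$. The average commutes with $\Gamma$, and
\[
\pa_u\bar f=\omega\cdot\overline{\na_vf},\qquad Y\bar f=\overline{Yf}-\overline{yf}.
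\]
Thus for \eqref{avg} it suffices to bound $\overline{\varpi f}$ and $\jb u^{-1}\pa_u\overline{\varpi f}$ in $L^2(w^2d\omega\,du)$ by $\|w\jb v^{-1}f\|_{L^2_v}$, where $\varpi=1$ or $\varpi=y$. The first bound follows from Jensen's inequality, because $w(u)\ls\jb y^Cw(r)$ and $\int_{S^2}e^{-|v\times\omega|^2/4}d\omega\ls\jb v^{-2}$.

For the second we use $\pa_u\overline{\varpi f}=u\,\overline{\varpi f}+m^{-1}\pa_u\Ra(\mu\varpi f)$. Let $I_i=\{i\le u^2<i+1\}$, and let $f_i$ be the restriction of $f$ to $\{i\le|v|^2<i+1\}$. On $I_i$ only the $f_{i+l}$ with $l\ge0$ contribute. We claim
\begin{equation}\label{shell}
\|m^{-1}\pa_u\Ra(\mu\varpi f_{i+l})\|_{L^2(S^2\times I_i)}\ls(1+l)^Ce^{-l/2}\|f_{i+l}\|_{L^2}.
\end{equation}
For $\varpi=1$ this is \eqref{plancherel}. For $\varpi=y$, cut $f_{i+l}$ into pieces $f_Q$ supported in unit cubes with centres $v_Q$. Then
\[
\Ra(\mu yf_Q)=\Ra\big(\mu(v-v_Q)f_Q\big)+(v_Q-u\omega)\Ra(\mu f_Q).
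\]
On the relevant supports $|y|^2\le l+1$, so $|v_Q-u\omega|\le1+\sqrt{l+1}$. In particular $O((1+l)^{3/2})$ cubes contribute at each $(\omega,u)$. Applying \eqref{plancherel} to each piece gives \eqref{shell}. Since $w(u)/\jb u\ls(1+l)^Cw(r)/\jb r$, Young's inequality in $i$ proves \eqref{avg}.

Averaging over the circles $\{\omega\cdot\sigma=\text{const}\}$ is a contraction on $L^2(S^2)$, and $\nu(r)\le\nu(u)$ for $|u|\le r$. Minkowski's inequality then gives \eqref{back}. For \eqref{back2} we may assume that $w$ is a power of $\jb r$, since $\nu^\kappa\sim\tau^{-\kappa}+\jb r^{-3\kappa}$. The part of $a$ where $\jb u\sim2^i$ affects the shell $\jb r\sim2^{i'}$ only if $i'\ge i-1$. By \eqref{back} and \eqref{plancherel}, the two operators have norms $O(2^{(i-i')/2})$ and $O(2^{-i'})$ between these regions. The resulting geometric series converge because $s'<\frac12$.
\end{proof}

The following lemma describes the dependence of the collision operator on the solution. Let $\Psi_\mu(u)$ be the function $\Psi$ for $G=\mu$, and put
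\[
\xi=\bar g_1,\quad\zeta=\jb u^{-1}\pa_u\bar g_1,\quad\vartheta=\jb u^2\,\Re(\Psi-\Psi_\mu),\qquad z=(\xi,\zeta,\vartheta),\qquad\Lambda=mJ(\Psi_\mu).
\]
The vector $z$ is linear in $g_1$.

\begin{lemma}\label{diel}
The function $\Lambda$ is even, $\Lambda\sim\jb u^{-3}$, and $|\Lambda^{(i)}|\ls\jb u^{-3-i}$. There is $\delta_0>0$ such that, if $|z|\le\delta_0$, then $\Psi\notin(-\infty,0]$ and
\begin{equation}\label{ab}
\alpha=\Lambda(1+\gamma),\qquad\beta=\Lambda(1+\gamma)\,\pa_u\log(1+\xi),\qquad\gamma=\zeta\mathcal N_1+\vartheta\mathcal N_2+e^{-u^2/4}\xi\mathcal N_3,
\end{equation}
with $|\gamma|\le\frac12$. The functions $\mathcal N_i(u,z)$ are holomorphic in $z$ on a fixed complex neighbourhood of $\{|z|\le\delta_0\}$, and they and all their $u$-derivatives are bounded.
\end{lemma}
\begin{proof}
Write $\Psi=a+ib$. Then
\[
a=\Re\Psi_\mu+\jb u^{-2}\vartheta,\qquad b=\pi m\,\big(u(1+\xi)-\jb u\zeta\big).
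\]
The function $\Re\Psi_\mu$ is smooth and even, and equals $1$ at $u=0$. At infinity it is $-u^{-2}+O(u^{-4})$, and this expansion may be differentiated. So $\Psi_\mu\notin(-\infty,0]$. Off that half-line $J$ is a positive real-analytic function of $(a,b)$. This gives all the assertions for bounded $u$.

For large $|u|$ and small $z$ we have $-k_0^2/2<a<0$ and $b\ne0$. Direct integration gives
\[
J=\frac{\pi|a|}{2|b|}+J_1,\qquad J_1=\frac14\log\frac{(k_0^2+a)^2+b^2}{a^2+b^2}+\frac a{2b}\Big(\arctan\frac b{k_0^2+a}-\arctan\frac ba\Big).
\]
Since $|b|\ll|a|\sim u^{-2}$, the function $J_1$ extends holomorphically to small complex $z$, with all $u$-derivatives of polynomial growth. Therefore
\[
\alpha=\frac{|\Re\Psi_\mu|-\jb u^{-2}\vartheta}{2|u|}\cdot\frac{1+\xi}{1+\xi-\zeta\jb u/u}+m(1+\xi)J_1 .
\]
At $z=0$ this gives the bounds on $\Lambda$. When $\zeta=\vartheta=0$, only the last term depends on $\xi$, and it has the factor $m$. Taylor's formula in $z$ now yields the expression for $\gamma$. The formula for $\beta$ follows from \eqref{C}.
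\end{proof}

We finally consider the linearized operators. Let $A_0=\Ra^*(\omega\otimes\omega\Lambda)$ and
\[
\cL_2f=-(\na_v-v)\cdot A_0\na_vf,\qquad\cL_1f=\cL_2f+(\na_v-v)\cdot\Ra^*(\omega\Lambda\pa_u\bar f).
\]
Let $\mathbf P_1$ and $\mathbf P_2$ be the orthogonal projections in $L^2(\mu\,dv)$ onto $\mathrm{span}\{1,v,|v|^2\}$ and onto the constants. Put $|f|_L^2=|\jb v^{-3/2}\na_vf|_\mu^2+|\jb v^{-1/2}f|_\mu^2$.

\begin{lemma}\label{linear}
For $\mathbf e\in\R^3$ we have $\mathbf e\cdot A_0\mathbf e\sim\jb v^{-3}(\ell|\mathbf e|^2+|v\times\mathbf e|^2)$. Moreover $A_0v=a_0(r)v$ with $a_0\sim\ell\jb r^{-3}$, and $\na\cdot(A_0v)=4\pi\Lambda(r)$. For $b\neq0$ we have $\pm\pa_v^bA_0\ls A_0$ as quadratic forms, and $|\pa_v^b(A_0v)|\ls\ell\jb v^{-3}$. Finally
\begin{equation}\label{coercive}
\langle\cL_if,f\rangle\gtrsim|(\mathbf I-\mathbf P_i)f|_L^2\quad(i=1,2),\qquad|\ell^{1/2}\jb v^{-1/2}f|_\mu^2\ls\langle\cL_2f,f\rangle+|\mathbf P_2f|_\mu^2 .
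\end{equation}
\end{lemma}
\begin{proof}
The radial and tangential eigenvalues of $A_0$ are
\[
a_0=\frac{2\pi}{r^3}\int_{-r}^ru^2\Lambda\,du\qquad\text{and}\qquad\frac\pi r\int_{-r}^r\Big(1-\frac{u^2}{r^2}\Big)\Lambda\,du .
\]
Together with Lemma \ref{diel}, this gives the statements on $A_0$. Next,
\[
\langle\cL_2f,f\rangle=\int_\Pi m^2J(\Psi_\mu)\,\overline{(\omega\cdot\na f)^2},\qquad\langle\cL_1f,f\rangle=\int_\Pi m^2J(\Psi_\mu)\Big(\overline{(\omega\cdot\na f)^2}-\big(\overline{\omega\cdot\na f}\big)^2\Big).
\]
Both forms are increasing in $J$, and $J(\Psi_\mu)\ge\lambda$ because $\Psi_\mu$ is bounded. For $J\equiv1$ they are, up to a constant, the forms of the linearized Landau-Coulomb operators. For these the first inequality in \eqref{coercive} is \cite[Lemmas 3 and 5]{G02} when $i=1$, and \cite[Lemma 2.1]{W} when $i=2$. The second inequality follows from the first and from
\[
\int\mu\,(v\cdot A_0v)f^2=\int\mu\,\big(4\pi\Lambda f^2+2f\,A_0v\cdot\na f\big)
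\]
by the Cauchy-Schwarz inequality.
\end{proof}

\section{Local solution and basic energy estimates}\label{energy}

We subtract from $h_2$ the free response to $\pa_t\phi$:
\[
\psi=\int_0^t\pa_t\phi(t',x-(t-t')v)\,dt',\qquad h_3=h_2-\psi .
\]
Then \eqref{heq} becomes
\begin{equation}\label{h13}
(\T+\cL_2)h_1-\na\phi\cdot\na_vh_3=\mathcal S_1,\qquad(\T+\cL_2)h_3-\na\phi\cdot\na_vh_1=\mathcal S_3,
\end{equation}
with
\begin{align*}
\mathcal S_1&=\cC1+(\cC+\cL_2)h_1+\pa_t\phi\,(h_3+\psi)+\na\phi\cdot\na_v\psi,\\
\mathcal S_3&=(\cC+\cL_2)h_3+\cC\psi+\pa_t\phi\,h_1 .
\end{align*}
The coefficients of $\cC$ depend on
\begin{equation}\label{cp}
g_1=c+p,\qquad c=\cosh\phi-1,\qquad p=h_1\cosh\phi-(h_3+\psi)\sinh\phi .
\end{equation}

Let $X_1,X_2,X_3$ be the components of $\na_v$, and $X_4,X_5,X_6$ those of $v\times\na_v$. Put $\ell_i=\ell$ for $i\le3$ and $\ell_i=1$ for $i>3$. The dissipation is
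\[
\cD_{*,w}(f)=\big\|w(\tau^{-1}+\ell\jb r^{-3})^{1/2}|f|_*\big\|_{L^2_r}^2+\sum_i\big\|w\,\ell_i^{1/2}\jb r^{-3/2}|X_if|_*\big\|^2_{L^2_r}.
\]
The commutator of a field $Z$ or $Y$ with $X_i$ is a combination of the $X_{i'}$, with $i'\le3$ if $i\le3$. Hence, with $w_P=w\nu^{n(P)}/\jb v$, Lemma \ref{linear} gives
\begin{equation}\label{Dequiv}
\cD_{*,w}(f)\sim\sum_{P\in\cP_*}\iint w_P^2\Big(\na_vPf\cdot A_0\na_vPf+(\tau^{-1}+\ell\jb v^{-3})|Pf|^2\Big)dx\,dv .
\end{equation}
All time norms are taken on an interval $[0,T]$. Define
\[
\cX_{*,w}(f)^2=\sup_t\|f\|_{*,w}^2+\int_0^T\cD_{*,w}(f)\,dt,\qquad\sL_{*,w}(f)=\big\|w\jb r^{-3/2}|f|_*\big\|_{L^2_{t,r}}.
\]
Let $\cY_{*,w}(\mathcal S)$ be the least constant such that
\[
\sum_{P\in\cP_*}\int_0^T\Big|\iint w_P^2\,P\mathcal S\,Pf\Big|\,dt\le\cY_{*,w}(\mathcal S)\,\cX_{*,w}(f)\quad\text{for all }f .
\]
If $\mathcal S=F_0+\sum X_iF_i$ and $|F_0|_*\le y_1+y_2$, an integration by parts gives
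\begin{equation}\label{dual}
\cY_{*,w}(\mathcal S)\ls\|wy_1\|_{L^1_tL^2_r}+\|w\nu^{-1/2}y_2\|_{L^2_{t,r}}+\sum_i\big\|w\,\ell_i^{-1/2}\jb r^{3/2}|F_i|_*\big\|_{L^2_{t,r}}.
\end{equation}
We write $\cX,\cY,\sL$ for the sums over $*\in\{0,1,2,Y\}$ with $w=W_*$, and $\cX^\chi,\cY^\chi,\sL^\chi$ for the sums with $w=\chi W_*$. The quantity to be controlled is
\begin{gather*}
\sN=\sN(T)=\cX(h_1)+\cX^\chi(h_3)+\Phi,\\
\Phi=\sup_t\tau^M\Big(\|\Gamma^{\le N}\phi\|_{H^2}+\|\Gamma^{\le N}\pa_t\phi\|_{H^1\cap\dot H^{-9/20}}\Big).
\end{gather*}
Let $\mathbb H$ be the space with norm $\|\jb v^{s-1}Z^{\le N}f\|_{L^2_{x,v}}$.

\begin{proposition}\label{local}
For small $\epsilon$ there is a unique solution of \eqref{VPBL} on a maximal interval $[0,T^*)$ such that $h_1,h_3\in C([0,T^*);\mathbb H)$ and, on each $[0,T]$ with $T<T^*$, $\sN(T)<\infty$ and $\sup|z|<\delta_0$. The function $\sN(T)$ is continuous and $\sN(0)\ls\epsilon$. If $\sN$ is bounded and $|z|\le\delta_0/2$ on $[0,T^*)$, then $T^*=\infty$.
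\end{proposition}

The main result of this section reduces everything to norms with a Gaussian weight. Put
\[
\mathsf B=\sum_{j=0}^2\big\|\tau^{q_j}\|\na_x^j\Gamma^{\le N-j}g_1\|_\mu\big\|_{L^2_t}+\big\|\|\Gamma^{\le N}g_2\|_\mu\big\|_{L^2_t}.
\]

\begin{proposition}\label{tail}
If $\sN$ is small, then $\sup|z|\ls\sN$, $\cX(p)\ls\sN$, and
\[
\cX(h_1)+\cX^\chi(h_3)\ls\epsilon+\sN^2+\Phi+\mathsf B .
\]
\end{proposition}

Both propositions are proved at the end of the section. We start with the linear estimate.

\begin{lemma}\label{lintail}
If $\Phi$ is small, solutions of \eqref{h13} satisfy
\[
\cX(h_1)+\cX^\chi(h_3)\ls\|(h_1,h_3)(0)\|_{\mathbb H}+\cY(\mathcal S_1)+\cY^\chi(\mathcal S_3)+\sL(h_1)+\sL^\chi(h_3).
\]
\end{lemma}
\begin{proof}
Let $w=W_*$ or $w=\chi W_*$, and $P\in\cP_*$. We have $\pa_t\chi\le0$ and $q_*<\kappa_*$. Also $\pa_t\log\nu\le-\tau^{-1}+\jb r^{-3}$ and $s+\frac1{50}<\frac12$. Hence
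\[
\pa_t\log w_P\le-\lambda\tau^{-1}+C\jb r^{-3},\qquad r\pa_r\log w_P\le-\tfrac12+C\jb r^{-2}.
\]
By Lemma \ref{linear},
\[
\int w_P^2f\,\cL_2f\,dv=\int\Big(w_P^2\,\na f\cdot A_0\na f+f\,\na w_P^2\cdot A_0\na f-w_P^2\big(a_0\,r\pa_r\log w_P+2\pi\Lambda\big)f^2\Big)dv .
\]
The middle term is at most half the first plus $Cw_P^2\jb v^{-3}f^2$. Let $\cD_P$ denote the summand in \eqref{Dequiv}. Since $\Lambda\ls\jb r^{-3}$ and $a_0\sim\ell\jb r^{-3}$, we obtain
\begin{equation}\label{basic}
\frac12\frac d{dt}\iint w_P^2|Pf|^2+\lambda\cD_P\le\iint w_P^2\,Pf\,(\T+\cL_2)Pf+C\iint w_P^2\jb v^{-3}|Pf|^2 .
\end{equation}

The fields $\Gamma$ commute with $\T+\cL_2$. The commutator $[P,\T]$ is a sum of operators $P'\in\cP_*$ in which one $\pa_v$ has become $\pa_x$. For these $w_P=\nu w_{P'}$, so they contribute $O(\cD_P^{1/2}\cD_{P'}^{1/2})$. The commutator $[P,\cL_2]f$ is a sum of terms
\[
\na\cdot(\pa_v^bA_0\na P'f)-\pa_v^b(A_0v)\cdot\na P'f,\qquad b\ne0,
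\]
where $P'\in\cP_*$ has fewer factors $\pa_v,Y$. By Lemma \ref{linear} they also contribute $O(\cD_P^{1/2}\cD_{P'}^{1/2})$. We multiply \eqref{basic} by $\lambda_1^{i}$, where $i$ is the number of factors $\pa_v,Y$ in $P$ and $\lambda_1$ is small, and sum over $P$. All these commutators are then absorbed.

It remains to treat the field. Let $w_P$ be formed with $W_*$. The terms in which $P$ falls entirely on $h_1,h_3$ add up to
\[
-\iint\na\phi\cdot\na_vw_P^2\;Ph_1\,Ph_3-\iint(1-\chi^2)w_P^2\;\na\phi\cdot\na_vPh_1\;Ph_3 .
\]
We have $\chi^{-1}\ls\tau^{K/50}$, and $\jb v\le2\tau^K$ on the support of $1-\chi^2$. So this expression is
\[
\ls\Phi\,\tau^{2K-M}\,\cD_{*,W_*}(h_1)^{1/2}\,\|h_3\|_{*,\chi W_*}.
\]
The other terms are products of some $\Gamma^{\le N}\na\phi$ and some $Z^{\le N}h_i$, with at most $N+1$ fields in all and at most one factor $t$. One of the two factors can be placed in $L^\infty_{x,\sigma}$. Since $\nu^{-1}\le\tau$, their norm in $L^2(w_P^2)$ is $\ls\Phi\tau^{K-M}(\|h_1\|_{0,W_0}+\|h_3\|_{0,\chi W_0})$. After integration in time, all field terms are $O\big(\Phi(\cX(h_1)+\cX^\chi(h_3))^2\big)$, and they are absorbed.
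\end{proof}

For the collision terms we use the identity
\[
\omega\cdot\na_v=\jb v^{-1}\sum_{i=1}^6e_iX_i,\qquad(e_1,e_2,e_3)=\frac{\omega+uv}{\jb v},\quad(e_4,e_5,e_6)=\frac{v\times\omega}{\jb v},\quad u=\omega\cdot v .
\]
It gives, with summation over $i,j$,
\begin{equation}\label{Cdec}
(\cC+\cL_2)f=X_i(a_{ij}X_jf)-d_jX_jf-X_i(b_if)+Sf,\qquad\cC1=S-\na_v\cdot B,
\end{equation}
where
\[
a_{ij}=\frac{\Ra^*(e_ie_j\Lambda\gamma)}{\jb v^2},\qquad d_j=\frac{\Ra^*(e_ju\Lambda\gamma)}{\jb v},\qquad b_i=\frac{\Ra^*(e_i\beta)}{\jb v},\qquad S=\Ra^*(u\beta).
\]
Here the factors $v/\jb v$ and $1/\jb v$ in $e_i$ are taken outside $\Ra^*$. What remains inside is polynomial in $(\omega,u)$, and $e_i$ has degree one in $u$ for $i\le3$ and degree zero for $i>3$.

\begin{lemma}\label{coef}
Assume that $\sP:=\cX(p)+\sup_t\tau^{10}|c|_0$ is small. Then
\begin{equation}\label{zbound}
\sup_{t,u}|z|_\circ\ls\sP,\qquad\sup_t\big\|\tW_*|z|_*\big\|_{L^2_u+L^\infty_u}\ls\sP .
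\end{equation}
There is a function $\rho(t)$ with $\|\rho\|_{L^2_t}\ls\sP$ such that, for $e\in\{d_j,\,b_i,\,S/\jb v\}$,
\begin{align}
|a_{ij}|_\circ+\theta^{-1}\tW_*|a_{ij}|_*&\ls\sP\,(\ell_i\ell_j)^{1/2}\jb r^{-3},\label{aij}\\
|e|_\circ+\theta^{-1}\tW_*|e|_*&\ls\min(\rho,\sP)\,\ell\,\jb r^{-2}.\label{db}
\end{align}
Moreover $S=S'+S''$, where
\begin{gather}
\big\|W_*\nu^{-1/2}(|S'|_*+|\na_v\cdot B|_*)\big\|_{L^2_{t,r}}\ls\sL(p)+\sup_t\tau^{10}|c|_0,\qquad\big\|W_*|S''|_*\big\|_{L^1_tL^2_r}\ls\sP^2,\label{Sest}\\
\big\|\sup_{r\ge1}|S|_\circ\big\|_{L^1_t}\ls\sP .\label{Ssup}
\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1. The functions $z$.} We have $\xi=c+\bar p$ and $\zeta=\pa_u\bar p/\jb u$. From $\jb u^2=\jb{u'}^2+(u-u')(u+u')$ we get
\[
\vartheta=c\,\jb u^2\,\Re\Psi_\mu-\int m\bar p\,du+\mathrm{p.v.}\!\int\frac{\jb{u'}^2\,\pa_u(m\bar p)(\omega,u')}{u-u'}\,du' .
\]
The Hilbert transform is bounded on $L^2$ and commutes with our vector fields. By \eqref{avg}, and by Sobolev's inequality in $u$ for the second bound,
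\begin{equation}\label{theta}
\begin{split}
\big\||\vartheta|_*\big\|_{L^2_u+L^\infty_u}&\ls|c|_*+\|p\|_{*,\jb r^{-6}},\\
\sup_u\big(|\vartheta|_\circ+e^{-u^2/8}|\xi|_\circ\big)&\ls|c|_1+\|p\|_{1,\jb r^{-6}}.
\end{split}
\end{equation}
Note that $W_*\jb r^{-3/2}\ge\tau^{q_*}\jb r^{-6}$. Now \eqref{zbound} follows from \eqref{theta}, \eqref{avg}, \eqref{emb} and \eqref{weights}.

\emph{Step 2. The functions $\gamma$ and $\beta$.} Put
\[
\sfb^0_*=|\zeta|_*+|\vartheta|_*+e^{-u^2/8}|\xi|_*,\qquad\sfb_*=\sfb_*^0+\sfb_\circ^0|z|_*,\qquad\mathfrak l=\log(1+\xi).
\]
We expand the functions in \eqref{ab} in power series of $z$ and use \eqref{prod} and \eqref{zbound}. This gives
\begin{equation}\label{gb}
|\gamma|_*+\jb u^{-1}|\pa_u\mathfrak l|_*+\jb u^2|\beta|_*\ls\sfb_*\ls|z|_*,\qquad|\mathfrak l|_*\ls|z|_* .
\end{equation}
Let $\rho^2=\sum_*\cD_{*,W_*}(p)+\tau^6|c|_0^2$. The second inequality in \eqref{avg} gives $\|\jb u^{-1/2}\zeta\|_{*,W_*}\ls\rho$. By \eqref{emb} we then have $\sup_u\jb u^{-1/2}|\zeta|_\circ\ls\rho$. Together with \eqref{theta} this yields
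\begin{equation}\label{bdiss}
\sup_u\jb u^{-1}\sfb_\circ^2\ls\rho^2,\qquad\int_{-r}^r\jb u^{-1}\big(\sfb_\circ^2+\tW_*^2\sfb_*^2\big)\,du\ls\ell(r)\,\rho^2 .
\end{equation}
For the product $\sfb^0_\circ|z|_*$ we have split $\tW_*|z|_*$ as in \eqref{zbound}. Its $L^2_u$ part is paired with the supremum of $\jb u^{-1/2}\sfb^0_\circ$, and its $L^\infty_u$ part with the integral of $\jb u^{-1}(\sfb_\circ^0)^2$.

\emph{Step 3. The coefficients.} By \eqref{back} and \eqref{gb},
\[
|a_{ij}|_*\ls\frac1{r\jb r^2}\int_{-r}^r\jb u^{n-3}|z|_*\,du,\qquad|e|_*\ls\frac1{r\jb r}\int_{-r}^r\jb u^{-1}\sfb_*\,du,
\]
where $n=2$ if $i,j\le3$, and $n\le1$ otherwise. We use $\tW_*(r)\ls\tW_*(u)$, the Cauchy-Schwarz inequality, and \eqref{zbound} or \eqref{bdiss}. This proves \eqref{aij} and \eqref{db}. The factor $\theta$ accounts for $r^{-1}\int_{-r}^r$ of an $L^2_u$ function when $r\le1$.

\emph{Step 4. The source.} By \eqref{ab}, $S=S'+S''$ with
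\[
S'=\Ra^*\big(\pa_u(u\Lambda\mathfrak l)-(u\Lambda)'\mathfrak l\big),\qquad S''=\Ra^*(u\Lambda\gamma\,\pa_u\mathfrak l).
\]
Also $\na_v\cdot B=\Ra^*\pa_u\beta$. For a weight $w$ as in \eqref{back2} we obtain
\begin{equation}\label{Slin}
\|S'\|_{*,w}+\|\na_v\cdot B\|_{*,w}\ls\|z\|_{*,w\jb u^{-3}}.
\end{equation}
Since $\kappa_*\ge\frac12$, we may take $w=W_*\nu^{-1/2}\le W_*\jb r^{3/2}$. Then \eqref{avg} and \eqref{theta} give the first bound in \eqref{Sest}.

Next, $|u\Lambda\gamma\,\pa_u\mathfrak l|_*\ls\jb u^{-1}\sfb_\circ\sfb_*$. So \eqref{back} and \eqref{bdiss} give
\[
|S''|_\circ+\theta^{-1}\tW_*|S''|_*\ls\rho^2\ell\jb r^{-1}.
\]
As $s<\frac12$, the function $V\theta\ell\jb r^{-1}$ is bounded in $L^2_r$. This proves the second bound in \eqref{Sest}, and \eqref{Ssup} for $S''$.

Finally $\na_vS'=\Ra^*\pa_u(\omega u\Lambda\pa_u\mathfrak l)$. By Sobolev's inequality in $r$, \eqref{Slin}, \eqref{back2} and \eqref{weights},
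\[
\sup_{r\ge1}|S'|_\circ\ls\|S'\|_{\circ,1}+\|\na_vS'\|_{\circ,1}\ls\|(p,\na_vp)\|_{1,\jb r^{-3}}+|c|_1\ls\tau^{-11/20}\rho .
\]
This is integrable in time, with integral $O(\sP)$.
\end{proof}

\begin{lemma}\label{coll}
If $\sP$ is small, then
\begin{gather*}
\cY((\cC+\cL_2)f)\ls\sP\,\cX(f),\qquad\cY^\chi((\cC+\cL_2)f)\ls\sP\,\cX^\chi(f),\\
\cY(\cC1)\ls\sP^2+\sL(p)+\sup_t\tau^{10}|c|_0 .
\end{gather*}
\end{lemma}
\begin{proof}
The last bound is \eqref{Sest} and \eqref{dual}. For the first two let $\chi'\in\{1,\chi\}$, and put
\[
\{f\}=\chi'\big(W_*|f|_*+\theta V|f|_\circ\big).
\]
By \eqref{hardy} and $V\ls W_1$, any weighted $L^2_r$ norm of $\{f\}$ is bounded by the corresponding norms of $\chi'W_*|f|_*$ and $\chi'W_1|f|_1$. By \eqref{prod}, \eqref{aij} and \eqref{db},
\begin{align*}
\chi'W_*\ell_i^{-1/2}\jb r^{3/2}|a_{ij}X_jf|_*&\ls\sP\,\ell_j^{1/2}\jb r^{-3/2}\{X_jf\},\\
\chi'W_*\jb r^{3/2}|b_if|_*&\ls\rho\,\ell\jb r^{-1/2}\{f\},\\
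\chi'W_*|d_jX_jf|_*&\ls\rho\,\ell\jb r^{-2}\{X_jf\}.
\end{align*}
The first two right sides are in $L^2_{t,r}$ and the third is in $L^1_tL^2_r$, with the required bound.

It remains to consider $Sf$. For $r\le1$, \eqref{db} gives $\chi'W_*|Sf|_*\ls\rho\{f\}$, which is in $L^1_tL^2_r$. For $r\ge1$ we have
\[
\chi'|Sf|_*\ls|S|_\circ\,\chi'|f|_*+\big(|S'|_*+|S''|_*\big)\sup_{r\ge1}\chi'|f|_\circ ,
\]
and we use \eqref{Ssup}, \eqref{Sest} and \eqref{emb}. Now \eqref{dual} completes the proof.
\end{proof}

The next lemma concerns $\psi$. Its second estimate expresses that a fast particle soon leaves the region where the field is.

\begin{lemma}\label{psi}
We have
\begin{equation}\label{psi1}
|\psi|_0+|\na_v\psi|_0\ls\Phi\,\tau^{N+1}\jb r^{-9/20},
\end{equation}
and for every function $\varphi(x)$,
\begin{equation}\label{psi2}
|\varphi\psi|_0+|\varphi\na_v\psi|_0\ls\Phi\,\tau^{N+2}\,r^{-19/20}\,\|\Gamma^{\le N}\varphi\|_{L^2}.
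\end{equation}
If $\sP$ is small, then $\cY^\chi(\cC\psi)\ls\Phi$.
\end{lemma}
\begin{proof}
For $P\in\cP_0$, both $P\psi$ and $P\na_v\psi$ are sums of terms
\[
\int_0^t(t-t')^n\,\mathsf w(t',x-(t-t')v)\,dt',\qquad n\le N+1,
\]
where $\mathsf w$ is one of $\Gamma^{\le N}\pa_t\phi$, $\na\Gamma^{\le N}\pa_t\phi$. By Plancherel's theorem in the variable $r\,k\cdot\sigma$, and by the trivial estimate,
\[
\int_{S^2}\Big|\int_0^te^{-i(t-t')r\,k\cdot\sigma}f(t')\,dt'\Big|^2d\sigma\ls\min\big(1,(r|k|)^{-1}\big)\int_0^t(1+t')^2|f(t')|^2\,dt' .
\]
The minimum is at most $(r|k|)^{-9/10}$. This gives \eqref{psi1}.

For $a>0$, the divergence theorem and Hardy's inequality give
\[
\int_{S^2}|\varphi(x_0+a\sigma)|^2d\sigma\le2\int_{|x-x_0|>a}\frac{|\varphi||\na\varphi|}{|x-x_0|^2}\,dx\ls\min(a^{-2},a^{-1})\|\varphi\|^2_{H^1}.
\]
By Fubini's theorem it follows that
\[
\|\varphi(x)\mathsf w(x-a\sigma)\|_{L^2_{x,\sigma}}\ls a^{-19/20}\min\big(\|\varphi\|_{H^1}\|\mathsf w\|_{L^2},\ \|\varphi\|_{L^2}\|\mathsf w\|_{H^1}\big).
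\]
In each Leibniz term at least one factor has a derivative to spare. We take $a=(t-t')r$ and integrate in $t'$ to get \eqref{psi2}.

The operator $-\cL_2$ has the form \eqref{Cdec}, with coefficients $a^0_{ij}(v)$ and $d^0_j(v)$ and with $b_i=S=0$. These coefficients and their derivatives are $O(\ell\jb v^{-3})$ and $O(\ell\jb v^{-2})$ respectively. Also $|X_j\psi|_0\ls\jb r|\na_v\psi|_0$ and $\tW_0\gtrsim\tau^{-1}$. So \eqref{aij}, \eqref{db} and \eqref{psi1} give $\cC\psi=F_0+\sum X_iF_i$ with
\[
|F_0|_0+\jb r^{3/2}|F_i|_0\ls\Phi\,\tau^{N+2}\,\theta\ell\jb r^{-19/20}.
\]
Finally $\chi W_*\ls\tau^{-N-8}\jb r^{21/50}$ and $\frac{21}{50}-\frac{19}{20}<-\frac12$. Thus \eqref{dual} gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
The functions $\phi$, $\na\phi$ and $\pa_t\phi$ decay like $\tau^{-M}$. This beats the factors $\chi^{-1}\ls\tau^{K/50}$ and the powers of $\tau$ in \eqref{psi2}. Also $\jb r^sr^{-19/20}\in L^2_r$. Hence \eqref{cp}, \eqref{prod} and \eqref{psi2} give
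\begin{equation}\label{ph1}
\cX(p-h_1)+\sup_t\tau^{10}|c|_0+\cY\big(\pa_t\phi(h_3+\psi)+\na\phi\cdot\na_v\psi\big)+\cY^\chi(\pa_t\phi\,h_1)\ls\sN^2 .
\end{equation}
In particular $\sP\ls\sN$, and $\sup|z|\ls\sN$ by \eqref{zbound}. Lemmas \ref{lintail}, \ref{coll} and \ref{psi} now yield
\[
\cX(h_1)+\cX^\chi(h_3)\ls\epsilon+\sN^2+\Phi+\sL(h_1)+\sL^\chi(h_3).
\]

Here we use the logarithm in the dissipation. The part of $\sL$ where $|v|\ge R$ is at most $\ell(R)^{-1/2}\cX$, and likewise for $\sL^\chi$. It is absorbed for a large fixed $R$.

On $\{|v|\le R\}$ we have $\nu\sim1$ and $W_*\sim\tau^{q_*}$. Since $q_Y\le q_1$ and $q_Y+1=q_2$, writing $Y=\na_v+t\na_x$ bounds the term $*=Y$ there by the terms $*=1$ and $*=2$. Interpolation in $v$ on the ball bounds the terms with $n(P)>0$ by a small multiple of the dissipation plus the terms with $n(P)=0$.

For $h_1$, the terms with $n(P)=0$ are $O(\mathsf B+\sN^2)$ by \eqref{ph1}. For $h_3$ they are $O(\mathsf B+\Phi+\sN^2)$. This follows from $\chi W_*\ls\tau^{-N-8}$ on the ball, from \eqref{psi1}, and from
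\begin{equation}\label{g2h2}
g_2=(h_3+\psi)\cosh\phi-(1+h_1)\sinh\phi .
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Suppose the solution is known up to a time $T_0\ge0$, with $\sup|z(T_0)|<\delta_0$. We iterate on $[T_0,T_0+T_1]$, starting with $G^0,\phi^0$ frozen at time $T_0$. Given $G^n,\phi^n$, let $F^{n+1}_\pm$ solve the linear Fokker-Planck equations
\[
(\T\mp\na\phi^n\cdot\na_v)F_\pm^{n+1}=Q(G^n,F^{n+1}_\pm),\qquad F_\pm^{n+1}(T_0)=F_\pm(T_0),
\]
and let $\phi^{n+1}$ be the potential of $F^{n+1}$. Write $F^{n+1}_\pm=\mu e^{\mp\phi^n}(1+h_1\pm(h_3+\psi^n))$. Then $(h_1,h_3)$ solves \eqref{h13} with $\phi^n$, $\psi^n$ and $\cC^n$. On a bounded time interval $\nu\sim1$, and all the weights $W_*,\chi W_*$ are comparable to $\jb r^s$. We use this one weight for $h_1$ and $h_3$, and only the family $\cP_0$.

\emph{Uniform bounds.} Assume that $p^n$ is bounded in $\mathbb H$, that $\phi^n$ and $\phi^{n-1}$ are bounded in the norm $\Phi$, and that $|z^n|\le\delta_0$. The chain rule replaces the power series in Step 2 of Lemma \ref{coef}. It gives \eqref{aij} and \eqref{db}, with $\sP$ and $\min(\rho,\sP)$ replaced by a constant, and it gives $\|\cC^n1\|_{\mathbb H}\le C$.

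We repeat the proof of Lemma \ref{lintail} with $\mathcal E=\|(h_1,h_3)\|^2_{\mathbb H}$. The leading field terms cancel. The term of $X_i(a_{ij}X_jh)$ in which all derivatives fall on $h$ is absorbed, because $|\gamma|\le\frac12$. Its other terms contain $X_jZ^{\le N-1}h$, and $\jb v^{-3/2}X_jZ^{\le N-1}h$ is controlled by $\mathcal E^{1/2}$. The remaining collision terms are of first order with bounded weights, and the sources are bounded as in Lemma \ref{psi}. Therefore
\[
\mathcal E'+\lambda\cD\le C(1+\mathcal E),
\]
where $\cD$ is the dissipation of $(h_1,h_3)$.

For the potential we use $\Delta\pa_t\phi^{n+1}=\na\cdot\int\mu vg_2^{n+1}dv$. The functions $\Gamma^{\le N}\phi^n$, $\psi^n$ differ in $L^2_x$ by $O(T_1)$ from functions which do not depend on $n$. So the high frequencies of $\phi^{n+1}$ and $\pa_t\phi^{n+1}$ are bounded in terms of $\mathcal E$ and the solution up to time $T_0$. The low frequencies are bounded by
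\[
\sup_k\Big(\big|\widehat{\Gamma^{\le N}g_2^{n+1}}\big|_\mu+\big|\widehat{\na\Gamma^{\le N}\phi^{n+1}}\big|\Big).
\]
This is estimated by the $L^2(\mu\,dv)$ energy identity for \eqref{geq} at fixed $k$, in which the quadratic fluxes are bounded in $L^1_x$; see \eqref{bulkprod}. It exceeds a fixed multiple of its value at $T_0$ by at most $CT_1^{1/2}$. The same identity bounds that value in terms of $\epsilon$, $T_0$ and $\sN(T_0)$.

Lastly, the equations bound $\pa_th$ with two derivatives and one power of $\jb v$ less. Since $s>0$, interpolation and \eqref{avg} show that $\sup|z^{n+1}(t)-z(T_0)|\to0$ as $T_1\to0$. So all the bounds propagate if $T_1$ is small.

\emph{Convergence.} The difference $f_\pm=e^{\pm\phi^n}(g_\pm^{n+1}-g^n_\pm)$ satisfies
\[
(\T\mp\na\phi^n\cdot\na_v\mp\pa_t\phi^n-\cC^n)f_\pm=e^{\pm\phi^n}\big[\cC^n-\cC^{n-1}\pm\na(\phi^n-\phi^{n-1})\cdot(\na_v-v)\big](1+g^n_\pm).
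\]
We multiply by $\jb v^{-6}f_\pm$ and integrate. The functions $g^n$, $\na_vg^n$, $v\cdot A_0v$ and $A_0^{-1/2}B^n$ are bounded. We have $(\cC^n-\cC^{n-1})(1+g^n)=(\na_v-v)\cdot U$, where by Lemma \ref{diel} and the Cauchy-Schwarz inequality in $\omega$,
\[
|A_0^{-1/2}U|^2\ls\Ra^*\big(\jb u^{-1}|z^n-z^{n-1}|^2\big).
\]
By the $L^2$ bounds behind \eqref{avg} and \eqref{theta}, it follows that $\|\jb v^{-3}A_0^{-1/2}U\|_{L^2}\ls\|\jb v^{-3}(g^n-g^{n-1})\|_{L^2}$. Also $\|\pa_t\na(\phi^{n+1}-\phi^n)\|_{L^2}\ls\|\jb v^{-3}f\|_{L^2}$. Hence the iteration contracts in the norm
\[
\sup_t\big(\|\jb v^{-3}g\|_{L^2}+\|\na\phi\|_{L^2}\big)
\]
for small $T_1$. The same estimate gives uniqueness.

The limit inherits the uniform bounds. Each $Z^{\le N}h_i$ lies in a weighted $L^2_{t,x}H^1_v$ and solves a transport equation with source in the dual space. By the usual mollification argument, it is continuous in time with values in weighted $L^2$, and it satisfies the energy identity. So $\sN$ is continuous. The bound $\sN(0)\ls\epsilon$ follows from \eqref{data} and \eqref{phi0}. The time $T_1$ depends only on bounds for $T_0$, $\sN(T_0)$ and $(\delta_0-\sup|z(T_0)|)^{-1}$. This gives the continuation criterion.
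\end{proof}

\section{Time decay and global solution}\label{global}

It remains to estimate $\Phi$ and $\mathsf B$. Throughout this section $\sN$ is small. By \eqref{geq},
\begin{equation}\label{bulk}
\begin{split}
(\T+\cL_1)g_1&=(\na_v-v)\cdot(U_1+U_1'),\\
(\T+\cL_2)g_2+v\cdot\na\phi&=(\na_v-v)\cdot U_2,\qquad-\Delta\phi=\langle g_2,1\rangle,
\end{split}
\end{equation}
where
\begin{gather*}
U_1=(A-A_0)\na_vg_1-g_1B-\Ra^*\big(\omega\,(mJ(\Psi)-\Lambda)\,\pa_u\bar g_1\big),\qquad U_1'=g_2\na\phi,\\
U_2=(A-A_0)\na_vg_2-g_2B+g_1\na\phi .
\end{gather*}
By \eqref{C}, $\mathbf P_1\cC(1+g_1)=0$, and hence $\mathbf P_1(\na_v-v)\cdot U_1=0$. The fields $\Gamma$ commute with the left sides of \eqref{bulk} and with $\mathbf P_1$. They commute with $(\na_v-v)\cdot$ up to a rotation of components. So the next lemma also applies to $\Gamma^{\le N}(g_1,g_2,\phi)$.

\begin{lemma}\label{fourier}
There are quadratic forms $\cH_1(k)\sim|\hat g_1|_\mu^2$ and $\cH_2(k)\sim|\hat g_2|_\mu^2+|k\hat\phi|^2$ such that
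\begin{align}
\pa_t\cH_1+\lambda\Big(|(\mathbf I-\mathbf P_1)\hat g_1|_L^2+\frac{|k|^2}{1+|k|^2}|\mathbf P_1\hat g_1|_\mu^2\Big)&\le C\big|\jb v^{3/2}(\hat U_1,\tau\hat U_1')\big|_\mu^2+\tau^{-2}\cH_1,\label{H1}\\
\pa_t\cH_2+\lambda\Big(\langle\cL_2\hat g_2,\hat g_2\rangle+|\ell^{1/2}\jb v^{-1/2}\hat g_2|_\mu^2+|k\hat\phi|^2\Big)&\le C|A_0^{-1/2}\hat U_2|_\mu^2 .\label{H2}
\end{align}
\end{lemma}
\begin{proof}
We use Kawashima's compensating function \cite{K}. For each unit vector $\omega$ there is a real skew-symmetric operator $\mathsf K(\omega)$ on $L^2(\mu\,dv)$, bounded uniformly in $\omega$ and with range in the polynomials of degree at most three, such that
\[
\Re\langle\mathsf K(\omega)(\omega\cdot v)f,f\rangle\ge\lambda|\mathbf P_1f|_\mu^2-C|(\mathbf I-\mathbf P_1)f|_L^2 .
\]
It depends only on the transport term and on $\mathbf P_1$. For small $\lambda_1$ set
\[
\cH_1=|\hat g_1|_\mu^2-\lambda_1\frac{|k|}{1+|k|^2}\langle i\mathsf K(k/|k|)\hat g_1,\hat g_1\rangle .
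\]
For a polynomial $\varphi$ we have $|\langle\cL_1f,\varphi\rangle|\le C_\varphi\langle\cL_1f,f\rangle^{1/2}$. The term $U_1$ is paired only with $(\mathbf I-\mathbf P_1)\hat g_1$ in the derivative of $|\hat g_1|^2_\mu$. The pairing of $U_1'$ with $\mathbf P_1\hat g_1$ is at most $\tau^{-2}\cH_1+C\tau^2|\hat U_1'|_\mu^2$. So \eqref{H1} follows from \eqref{coercive}.

For \eqref{H2} we follow \cite{W}. Let $E=ik\hat\phi$, $n=\langle\hat g_2,1\rangle$ and $\jmath=\langle\hat g_2,v\rangle$. Then $\pa_tE=k(k\cdot\jmath)/|k|^2$, so
\[
\tfrac12\pa_t\big(|\hat g_2|^2_\mu+|E|^2\big)+\langle\cL_2\hat g_2,\hat g_2\rangle=-\Re\langle\hat U_2,\na_v\hat g_2\rangle .
\]
Moreover $ikn=|k|^2E$, and therefore
\[
\pa_t\jmath=-(1+|k|^2)E+O\Big(\jb k\big(\langle\cL_2\hat g_2,\hat g_2\rangle^{1/2}+|A_0^{-1/2}\hat U_2|_\mu\big)\Big).
\]
We have $(1+|k|^2)|E|^2=|E|^2+|n|^2$ and $|\jmath|^2\ls\langle\cL_2\hat g_2,\hat g_2\rangle$. Hence $\cH_2=|\hat g_2|^2_\mu+|E|^2+\lambda_1\Re(\jmath\cdot\overline E)$ satisfies \eqref{H2}, by \eqref{coercive}.
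\end{proof}

In the presence of a Gaussian, polynomial weights cost nothing. Put $[f]_j=\|f\|_{j,\jb r^{-6}}$. Since $\nu\ge\jb r^{-3}$, this controls velocity derivatives with no factor of time. In a Leibniz term, the factor with at most half of the fields $Z$ is bounded in $v$, or in $(\omega,u)$, up to a polynomial weight, by Sobolev's inequality. Arguing in $x$ as in Lemma \ref{product}, we get for every $l$
\begin{equation}\label{bulkprod}
\begin{split}
\|\jb v^l\na_x^j\Gamma^{\le N-j}(fg)\|_\mu&\ls[f]_j[g]_1+[f]_1[g]_j,\\
\|\jb v^l\Gamma^{\le N}(fg)\|_{L^2(\mu\,dv;L^1_x)}&\ls[f]_0[g]_0 .
\end{split}
\end{equation}
By \eqref{back} the same bounds hold for $\Ra^*(fg)$ when $f,g$ are functions on $\Pi$. From Proposition \ref{tail}, \eqref{zbound}, \eqref{theta}, \eqref{gb}, \eqref{avg} and \eqref{back2} we have
\begin{equation}\label{temper}
\begin{split}
\sup_t\tau^{q_j}\big([g_1]_j+[A-A_0]_j+[B]_j+[mJ(\Psi)-\Lambda]_j\big)&\ls\sN,\\
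\big\|\tau^{q_j}\big([g_1]_j+[\na_vg_1]_j+[\pa_u\bar g_1]_j\big)\big\|_{L^2_t}&\ls\sN .
\end{split}
\end{equation}
From \eqref{g2h2} and \eqref{psi1} we have the crude bound
\begin{equation}\label{crude}
\sup_t\tau^{-K}[g_2]_0+\big\|\tau^{-K}[\na_vg_2]_0\big\|_{L^2_t}\ls\sN .
\end{equation}

We shall use the following elementary fact twice.

\begin{lemma}\label{ode}
Let $q\ge0$, and let nonnegative functions satisfy $\cH'+\cK\le y+\tau^{-2}\cH$. Assume that, for $\tau\ge C$,
\[
(q+1)\tau^{-1}\cH\le\tfrac12\cK+y_1+Ce^{-\tau/8}\sN^2 .
\]
Then for every $\delta>0$,
\[
\tau^q\cH(t)+\frac12\int_0^t\tau^q\cK\le C_\delta\Big(\cH(0)+\int_0^t\tau^qy\Big)+\int_0^t\tau^qy_1+\delta^2\sN^2 .
\]
\end{lemma}
\begin{proof}
We have $(\tau^q\cH)'+\tau^q\cK\le\tau^qy+(q+1)\tau^{q-1}\cH$. Use Gronwall's lemma for $\tau\le R$ and the hypothesis for $\tau\ge R$. Choose $R$ so that $C\int_R^\infty\tau^qe^{-\tau/8}d\tau\le\delta^2$.
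\end{proof}

\begin{proposition}\label{difference}
With $R(t)=(\tau\log(e\tau))^{1/3}$ we have
\begin{equation}\label{stretched}
\|g_2\|_\mu+\|\na\phi\|_{L^2}\ls(\epsilon+\sN)\,e^{-\lambda R(t)^2}.
\end{equation}
For every $\delta>0$,
\[
\Phi+\big\|\|\Gamma^{\le N}g_2\|_\mu\big\|_{L^2_t}\le C_\delta(\epsilon+\sN^2)+C\delta\sN .
\]
\end{proposition}
\begin{proof}
\emph{Step 1. No derivatives.} By \eqref{zbound}, $|\gamma|\ls\sN$, so $\pm(A-A_0)\ls\sN A_0$. The Cauchy-Schwarz inequality in $\omega$ gives
\[
|A_0^{-1/2}B|^2\le\Ra^*(\beta^2/\Lambda)\ls\frac1r\int_{-r}^r\jb u^{-1}|\zeta|_\circ^2\,du\ls\sN^2\jb r^{-1}.
\]
Here we used $\sup_u|\zeta|_\circ+\|\zeta\|_{1,W_1}\ls\sN$ and $W_1\gtrsim1$. Also $\sup_x|\jb v^{3/2}g_1|_\mu\ls\sN$.

Let $\cH=\int\cH_2\,dk$, and let $\cK$ be the integral in $k$ of the dissipation term in \eqref{H2}. The bounds just given show that $\|A_0^{-1/2}U_2\|_\mu^2\ls\sN^2\cK$. Thus $\cH'+\frac12\cK\le0$. We split the velocity integral at $|v|=R(t)$ and use \eqref{crude} on the outer part:
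\[
\cH\ls\frac{R}{\ell(R)}\,\cK+e^{-R^2/8}\sN^2 .
\]
Since $(R^2)'\ls\ell(R)/R$, it follows for small $\lambda$ that
\begin{equation}\label{zero}
e^{2\lambda R^2}\cH(t)+\int_0^te^{2\lambda R^2}\cK\ls\epsilon^2+\sN^2 .
\end{equation}
This proves \eqref{stretched}.

\emph{Step 2. Up to $N-1$ derivatives.} H\"older's inequality gives $\|\mu^{1/4}f\|_{L^2}\ls\|\mu f\|_{L^2}^{1/8}[f]_0^{7/8}$. Integration by parts gives
\[
\|\mu^{1/4}Z^{\le i}f\|_{L^2}^2\ls\|\mu^{1/4}Z^{\le i-1}f\|_{L^2}\,[f]_0\qquad\text{for }1\le i\le N-1 .
\]
We apply these to $g_2$, $\na_vg_2$ and $\na\phi$, and use \eqref{zero} and \eqref{crude}. For every $q$ we obtain
\begin{equation}\label{lower}
\big\|\tau^q\mathsf l\big\|_{L^2_t}\le C_q(\epsilon+\sN),\qquad\mathsf l:=\|\mu^{1/4}Z^{\le N-1}(g_2,\na_vg_2,\na\phi)\|_{L^2_{x,v}}.
\end{equation}

\emph{Step 3. $N$ derivatives.} Now let $\cH$ and $\cK$ be summed over $\Gamma^{\le N}(g_2,\phi)$. In $\Gamma^{\le N}U_2$, the terms in which all derivatives fall on $g_2$, $\na_vg_2$ or $\na\phi$ are absorbed as in Step 1. By the argument for \eqref{bulkprod} and by \eqref{temper}, the others are $O(\sN\,\mathsf l)$ in $L^2(\jb v^3\mu)$. Hence $\cH'+\frac12\cK\le C\sN^2\mathsf l^2$. Splitting at $|v|=\tau^{1/2}$ gives $\cH\ls\tau^{1/2}\cK+e^{-\tau/8}\sN^2$. Lemma \ref{ode} with $q=60M$, and \eqref{lower}, yield
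\begin{equation}\label{top}
\tau^{60M}\cH(t)+\int_0^t\tau^{60M}\cK\le C_\delta(\epsilon^2+\sN^4)+C\delta^2\sN^2 .
\end{equation}

\emph{Step 4. Low frequencies.} By \eqref{top}, \eqref{crude} and H\"older's inequality as in Step 2, the $L^2_t$ norm of $\|\mu^{1/4}\Gamma^{\le N}(g_2,\na_vg_2,\na\phi)\|_{L^2}$ is $O(\epsilon+\sN)$. So the argument for the second bound in \eqref{bulkprod}, with \eqref{lower}, gives
\[
\|A_0^{-1/2}\Gamma^{\le N}U_2\|_{L^2_tL^2(\mu\,dv;L^1_x)}\ls\sN(\epsilon+\sN).
\]
By \eqref{H2} and \eqref{data}, $\sup_{t,k}\cH_2\ls\epsilon^2+\sN^4$, where $\cH_2$ is summed over $\Gamma^{\le N}$. Splitting at $|k|=\tau^{-20M}$ we find
\[
\int_{|k|\le1}|k|^{-29/10}\cH_2\,dk\ls\tau^{-2M}\sup_k\cH_2+\tau^{58M}\cH .
\]
Finally, $|k\hat\phi|$, $|k|^2|\hat\phi|$ and $|k\,\pa_t\hat\phi|$ are all $O(\cH_2^{1/2})$, and likewise after applying $\Gamma^{\le N}$. Together with \eqref{top}, this bounds every term of $\Phi$ as claimed.
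\end{proof}

\begin{proposition}\label{sum}
For $j=0,1,2$ and every $\delta>0$,
\[
\|\na_x^j\Gamma^{\le N-j}g_1\|_\mu\le\big(C_\delta(\epsilon+\sN^2)+C\delta\sN\big)\,\tau^{-\frac34-\frac j2}.
\]
\end{proposition}
\begin{proof}
Let $U=\jb v^{3/2}(U_1,\tau U_1')$. By \eqref{bulkprod} and \eqref{temper} for $U_1$, and by \eqref{crude} and the decay of $\phi$ for $U_1'$,
\[
\|\Gamma^{\le N}U\|_{L^2_tL^2(\mu\,dv;L^1_x)}+\big\|\tau^{q_j+q_1}\|\na_x^j\Gamma^{\le N-j}U\|_\mu\big\|_{L^2_t}\ls\sN^2 .
\]
Let $\cH_1$ be summed over $\Gamma^{\le N-j}g_1$. The first bound and \eqref{H1} give $\sup_{t,k}\cH_1\ls\epsilon^2+\sN^4$.

Let $\cH=\int|k|^{2j}\cH_1\,dk$, and let $\cK$ be the same integral of the dissipation term in \eqref{H1}. We split $(\mathbf I-\mathbf P_1)\hat g_1$ at $|v|=\tau^{1/2}$, and $\mathbf P_1\hat g_1$ at $|k|^2=C_1/\tau$. For $\tau\ge C_1$ this gives
\[
\cH\ls\big(\tau^{1/2}+\tau/C_1\big)\cK+e^{-\tau/8}\sN^2+(C_1/\tau)^{j+\frac32}(\epsilon^2+\sN^4).
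\]
For $C_1$ large, Lemma \ref{ode} applies with $q=j+\frac74$ and $y_1=C\tau^{-j-5/2}(\epsilon^2+\sN^4)$. Since $q\le2(q_j+q_1)=j+2-4\eta$, we have $\int\tau^qy\ls\sN^4$. Also $\int_0^t\tau^qy_1\ls\tau^{1/4}(\epsilon^2+\sN^4)$. Dividing by $\tau^q$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Global solution and decay.} Since $q_j-\frac34-\frac j2=-\frac12-\eta$, Propositions \ref{difference} and \ref{sum} give
\[
\Phi+\mathsf B\le C_\delta(\epsilon+\sN^2)+C\delta\sN .
\]
We insert this in Proposition \ref{tail} and fix $\delta$ small. We obtain
\[
\sN(T)\le C\big(\epsilon+\sN(T)^2\big)
\]
whenever $T<T^*$ and $\sN(T)$ is below a fixed threshold. The function $\sN$ is continuous and $\sN(0)\ls\epsilon$. So for small $\epsilon_0$ we have $\sN\ls\epsilon$ and $|z|\ls\epsilon$ on $[0,T^*)$. By Proposition \ref{local}, $T^*=\infty$. The solution is classical by Sobolev's inequality. By Lemma \ref{diel}, $\varepsilon=1+|k|^{-2}\Psi$ never vanishes. Proposition \ref{sum} gives \eqref{sumdecay}, and \eqref{stretched} gives \eqref{diffdecay}.

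\emph{Step 2. The pointwise bound.} By \eqref{prod} and \eqref{emb} for $r\ge1$, and by Sobolev's inequality for $r\le1$, we have $|h_1|\ls\epsilon$. Sobolev's inequality and \eqref{psi1} also give the crude bound $|h_2|+|\na_vh_1|+|\na_vh_2|\ls\epsilon\tau^K$. By \eqref{heq}, the ratio $f=h_2/(1+h_1)$ satisfies
\[
\big(\T-A:\na_v^2-\mathbf d\cdot\na_v\big)f=\pa_t\phi\,(1-f^2)+\frac{\na\phi\cdot(\na_vh_1-f\na_vh_2)}{1+h_1},
\]
where $A\ge0$, and $A$ and $\mathbf d$ are bounded on bounded time intervals. The right side is $O(\epsilon\tau^{2K-M})$, which is integrable in time. The maximum principle gives $|f|\ls\epsilon$. Since $F_\pm=\mu e^{\mp\phi}(1+h_1)(1\pm f)$ and $|\phi|\ls\epsilon$, this proves \eqref{pointwise}.
\end{proof}

\end{document}
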